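\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\An}{\mathbb A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Ruijsenaars--Schneider with infinitely many particles]{The elliptic Ruijsenaars--Schneider model with infinitely many particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The elliptic Ruijsenaars--Schneider model of $N$ particles on a circle is written as an evolution equation for a measure with $N$ atoms. The equation makes sense for every finite positive measure. For smooth densities it is the intermediate long wave equation with discrete Laplacian. We prove that every measure has a unique global solution, which depends continuously on the data and is almost periodic in time. Almost periodicity comes from an estimate for the invariant tori which is independent of $N$. The flow also preserves the multiplicative chaos of the Gaussian free field of an annulus.
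\end{abstract}

\maketitle

\section{Introduction}

Fix $q_1,q_2\in(0,1)$, put $q=q_1q_2$, and let $\wp$ have periods $2\pi$ and $i\log q$. The repulsive elliptic Ruijsenaars--Schneider model on the circle $\TT$ has the Hamiltonian
\begin{equation}\label{ham}
H=\sum_{j=1}^N m_j,\qquad m_j=e^{p_j}\prod_{k\ne j}v(\theta_j-\theta_k),\qquad
v(\theta)=\bigl[\wp(\theta)-\wp(i\log q_1)\bigr]^{1/2}.
\end{equation}
Give the $j$th particle the weight $m_j$, and form the measure $\mu=\sum m_j\delta_{\theta_j}$. Hamilton's equations then say that, for every smooth $\varphi$,
\begin{equation}\label{eq}
\frac{d}{dt}\int\varphi\,d\mu_t=\frac12\iint K(\theta-\theta')\bigl(\varphi(\theta)-\varphi(\theta')\bigr)\,d\mu_t(\theta)\,d\mu_t(\theta'),
\end{equation}
where
\begin{equation}\label{K}
K=-\frac{2v'}{v}=\sum_{n\ge1}2\kappa_n\sin n\theta,\qquad
\kappa_n=\frac{(1-q_1^n)(1-q_2^n)}{1-q^n}.
\end{equation}
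The kernel $K$ is $\cot(\theta/2)$ plus a smooth function, and the integrand in \eqref{eq} is extended to the diagonal by continuity.

The number $N$ does not occur in \eqref{eq}. If $d\mu=\eta\,d\theta/2\pi$ with $\eta$ smooth, the equation reads
\begin{equation}\label{pde}
\partial_t\eta=\eta\cdot(K*\eta),
\end{equation}
where $K*$ is the Fourier multiplier $-i\kappa_n$, with $\kappa_{-n}=-\kappa_n$ and $\kappa_0=0$. Our subject is the dynamics of \eqref{eq} on all finite positive measures.

\subsection{Historical background}

The model \eqref{ham} was introduced by Ruijsenaars and Schneider \cite{RS}. For each fixed $N$, Krichever and Zabrodin \cite{KZ} linearised its flow on the Jacobian of a spectral curve covering the elliptic curve.

Several trigonometric and hyperbolic members of the family come from Poisson--Lie versions of the reduction of Kazhdan, Kostant and Sternberg \cite{KKS}; see Feh\'er and Klim\v c\'\i k \cite{FK} and Marshall \cite{Mar}. In \cite{Mar} the reduction of the Heisenberg double of $SU(n,n)$ ends in the constraint
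\begin{equation}\label{kks}
T^\dagger\Sigma^2T=\alpha^2\Sigma^2+uu^\dagger,
\end{equation}
with $T$ unitary, $\Sigma$ positive and $u$ a vector. The present work starts from this equation. Its solution $\Sigma^2$ is a geometric series determined by the spectral measure of $T$ at $u$, and the series converges whether or not that measure has finitely many atoms. The Lax operator used below is an elliptic version of this series.

Equation \eqref{pde} was proposed by Shiraishi and Tutiya \cite{ST} as the periodic intermediate long wave (ILW) equation with discrete Laplacian. They gave a Lax formalism, a Poisson structure, commuting integrals and special solutions, and showed that the ILW and Benjamin--Ono equations are limits of it. Koroteev and Sciarappa \cite{KS} related its quantisation to the large $N$ limit of the quantum Ruijsenaars model. Zabrodin and Zotov \cite{ZZ} related the classical equation to a self-dual form of the particle model. We know of no earlier global result on its initial value problem.

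For other integrable equations on the circle, almost periodicity was proved by McKean and Trubowitz for KdV \cite{MT}, using curves of infinite genus, and by G\'erard and Kappeler for the Benjamin--Ono equation \cite{GK}, using Birkhoff coordinates. Gassot and Laurens \cite{GL} proved well-posedness of the ILW equation in $H^s(\TT)$, $s>-\frac12$, by treating it as a perturbation of the Benjamin--Ono equation. A link between multiplicative chaos and a spectral transform on the circle was found by Chhaibi and Najnudel \cite{CN}, who computed the law of its Verblunsky coefficients.

\subsection{Summary of the results}

Let $\cM$ be the set of nonzero finite positive measures on $\TT$, with the weak topology. Write $z=e^{i\theta}$, $\hat\mu(k)=\int z^{-k}d\mu$ and $H=\mu(\TT)$. A \emph{solution} is any continuous curve in $\cM$ which satisfies \eqref{eq}. Put $\tau=\max(q_1,q_2)$. Constants $C$ depend only on $q_1,q_2$, and constants $C_k$ also on $k$.

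\begin{theorem}\label{T1}
Every $\mu_0\in\cM$ is the initial value of a solution $\mu_t$, $t\in\RR$, and this is the only solution on any interval containing $0$. The map $(t,\mu_0)\mapsto\mu_t$ is continuous. On measures with $N$ atoms it is the flow of \eqref{ham}.
\end{theorem}

In particular the particle model has a mean field limit for every weakly convergent sequence of data. No regularity of the limit is needed.

\begin{theorem}\label{T2}
Every solution is almost periodic. More precisely, there are a continuous map $F:(\RR/2\pi\ZZ)^{\mathbb N}\to\cM$ and frequencies $\omega=(\omega_n)$, with $\sum|\omega_n|\le H$, such that $\mu_t=F(t\omega)$ and
\begin{equation}\label{lip}
\bigl|\widehat{F(\vartheta)}(k)-\widehat{F(\vartheta')}(k)\bigr|\le C_kH\sum_{n\ge1}\tau^{n/16}\operatorname{dist}(\vartheta_n,\vartheta'_n)\qquad(k\in\ZZ).
\end{equation}
\end{theorem}

The constants do not depend on the solution. Macroscopic recurrence times of the particle model therefore do not grow with $N$.

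\begin{corollary}\label{rec}
Given a solution, $k\ge1$, $t_0>0$ and $0<\varepsilon<\frac12$, there is an integer $j$ with $1\le j\le\exp(C_k\log^2\varepsilon)$ such that $|\hat\mu_{t+jt_0}(l)-\hat\mu_t(l)|\le\varepsilon H$ for all $t\in\RR$ and $|l|\le k$.
\end{corollary}

Two further classes of measures are preserved. For real $X\in H^{1/2}(\TT)$ put $\cE(X)=\sum_{n\ge1}n|\hat X(n)|^2/\kappa_n$.

\begin{theorem}\label{T3}
If $d\mu_0=e^{X_0}d\theta/2\pi$ with $X_0\in H^{1/2}$, then $d\mu_t=e^{X_t}d\theta/2\pi$, where $X_t\in H^{1/2}$ and $\partial_tX=K*e^X$. The mean of $X_t$ and $\cE(X_t)$ are conserved. In the norm of $H^{1/2}$, the flow is continuous and every solution is almost periodic.
\end{theorem}

\begin{theorem}\label{T4}
Let $0<\gamma<\sqrt2$, and let $X$ be the centred Gaussian field on $\TT$ with covariance $\gamma^2\sum_{n\ge1}\kappa_nn^{-1}\cos n(\theta-\theta')$. The law of the multiplicative chaos $e^{X-\frac12\EE X^2}d\theta/2\pi$ is invariant under the flow.
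\end{theorem}

The field $X/\gamma$ is the Dirichlet free field of the annulus
\[
\An=\{\sqrt{q_2}<|z|<1/\sqrt{q_1}\},
\]
restricted to $\TT$ and with its mean removed.

The Lax operator acts on the Hardy space of $\An$, which does not depend on $\mu$. Uniqueness then follows from a Liouville argument in the spectral parameter (Section \ref{ivp}). Theorem \ref{T2} is proved without curves of infinite genus. For $N$ particles, half of the spectral curve is a planar domain. The derivatives of an observable along the invariant torus are the boundary values of a harmonic function on this domain, and one barrier function bounds them for all $N$ (Sections \ref{curve} and \ref{tori}).

We do not construct action variables for infinite $N$, and we do not prove persistence of regularity above $H^{1/2}$. The $BC_n$ models are not treated.

\section{The phase space}

For smooth $\varphi$ and $g$ define
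\[
[\varphi,g]_\mu=\frac12\iint K(\theta-\theta')\bigl(\varphi(\theta)g(\theta')-g(\theta)\varphi(\theta')\bigr)\,d\mu(\theta)\,d\mu(\theta').
\]
This is continuous in $(\mu,\varphi,g)\in\cM\times C^1\times C^1$, and it is bounded by $C\|\varphi\|_{C^1}\|g\|_{C^1}H^2$. The right-hand side of \eqref{eq} is $[\varphi,1]_\mu$, so $H$ is conserved. For a smooth density,
\begin{equation}\label{smoothbr}
[\varphi,g]_\mu=\int\varphi\,\eta\,K*(g\eta)\,\frac{d\theta}{2\pi}.
\end{equation}

Let $\cM_N$ be the manifold of measures with exactly $N$ atoms. Formula \eqref{ham} identifies it with the particle phase space, which has $\{\theta_j,p_k\}=\delta_{jk}$. A function $G$ of $\mu$ has \emph{gradient} $g$ if $\delta G=\int g\,d(\delta\mu)$.

\begin{proposition}\label{bracket}
If $G$ has gradient $g$, then $\{\int\varphi\,d\mu,G\}=[\varphi,g]_\mu$ on $\cM_N$. In particular the flow of $H$ solves \eqref{eq}.
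\end{proposition}

\begin{proof}
From \eqref{ham} and \eqref{K} we get $\{\theta_j,m_k\}=\delta_{jk}m_j$, and $\{m_j,m_k\}=K(\theta_j-\theta_k)m_jm_k$ for $j\ne k$. Also $\partial G/\partial m_j=g(\theta_j)$ and $\partial G/\partial\theta_j=m_jg'(\theta_j)$. The bracket is therefore
\[
\sum_{j\ne k}K(\theta_j-\theta_k)m_jm_k\varphi(\theta_j)g(\theta_k)+\sum_jm_j^2(\varphi'g-g'\varphi)(\theta_j).
\]
As $K(\theta)\sim2/\theta$, these sums are the off-diagonal and diagonal parts of $[\varphi,g]_\mu$.
\end{proof}

\section{The Lax operator}

\subsection{Commuting Hamiltonians}

On Laurent series $f=\sum f_nz^n$ consider the Hermitian forms
\[
Q_1(f,g)=\sum q_1^{-n}f_n\bar g_n,\qquad Q_2(f,g)=\sum q_2^{n}f_n\bar g_n.
\]
They are the $L^2$ products on the two boundary circles of $\An$. Let $\cH$ be the Hardy space with product $Q_1+Q_2$, and let $U$ be multiplication by $z$. Then
\begin{equation}\label{Unorm}
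\|U\|\,\|U^{-1}\|\le q^{-1/2}.
\end{equation}
Write $\langle f,g\rangle_\mu=\int f\bar g\,d\mu$. For $x\in\CC^*\setminus(-q^\ZZ)$ define
\begin{equation}\label{B}
B_xf=\sum_{n\in\ZZ}a_n(x)\,\langle f,z^n\rangle_\mu\,z^n,\qquad a_n(x)=\frac1{q_1^{-n}+xq_2^n}.
\end{equation}
This is a trace class operator on $\cH$, norm continuous in $\mu$. Its range consists of functions holomorphic in $q_2<|z|<1/q_1$. It satisfies
\begin{equation}\label{Bprop}
(Q_1+xQ_2)(B_xf,g)=\langle f,g\rangle_\mu,\qquad U^{-1}B_xU=q_1B_{qx}.
\end{equation}
Formula \eqref{B} also defines an operator on $L^2(\mu)$, with the same nonzero spectrum. That operator is self-adjoint for real $x$, and it is positive and injective for $x>0$. At $x=-1$ there is a simple pole with residue $\langle\,\cdot\,,1\rangle_\mu1$.

\medskip\noindent\textbf{Remark.}
As $q_2\to0$ with $x=\sqrt{q_2}$, the operator tends to $B=\sum_{n\ge0}q_1^n\langle\,\cdot\,,z^n\rangle_\mu z^n$. Then $T=U$, $\Sigma^2=UBU^\dagger$ and $u=1$ solve \eqref{kks} with $\alpha^2=q_1$. On $\cM_N$, $B_x$ is the usual elliptic Lax matrix up to gauge. For a smooth density, its eigenvalue problem is a three-term difference equation of the kind used in \cite{ST}.
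\medskip

A \emph{real point} of $\mu$ is a pair $P=(x_P,\lambda_P)$, where $x_P\ne-1$ is real, $q<|x_P|\le1$, and $\lambda_P$ is a simple nonzero eigenvalue of $B_{x_P}$. Let $f_P\in\cH$ be an eigenfunction with $\langle f_P,f_P\rangle_\mu=1$. By \eqref{Bprop} and first order perturbation theory, the Hamiltonian
\[
G_P=\log|\lambda_P|\quad\text{has gradient}\quad|f_P|^2.
\]
We add one more real point $P_\infty$, with $x_P=-1$, $f_P=H^{-1/2}$ and $G_P=\log H$. It corresponds to the simple eigenvalue $H$ of $(1+x)B_x$ at $x=-1$. Hence it is a limit of ordinary real points, with convergence of $f_P$. In all cases the Riesz projection of the eigenvalue is $\langle\,\cdot\,,f_P\rangle_\mu f_P$.

\subsection{Computation of the Lax partner}

Put $d_n=(1-q_1^n)/(1-q^n)$ for $n\ne0$, and $d_0=0$. Then $d_n-d_{-n}=\kappa_n$. The two series
\[
\rho_y(u)=\sum_{n\in\ZZ}\frac{u^n}{1-yq^n}\quad(y\in\CC^*\setminus q^\ZZ),\qquad\rho(u)=\sum_{n\in\ZZ}d_nu^n
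\]
converge for $q_2<|u|<1$. Each is $1/(1-u)$ plus a function holomorphic in $q_2<|u|<1/q_1$. For a real point $P$, and $y=x/x_P$, define
\begin{equation}\label{M}
(M^P_xf)(z)=-i\int\overline{f_P(z')}\Bigl[\rho_y(z/z')f_P(z)f(z')-\rho(z/z')f_P(z')f(z)\Bigr]d\mu(z').
\end{equation}

The poles at $z=z'$ cancel. On $\partial\An$ both kernels and $f_P$ are bounded. So the integrand is a norm continuous function of $z'\in\TT$ with values in the bounded operators on $\cH$. It follows that $M^P_x$ is bounded, and norm continuous in $\mu$ and $P$. It is holomorphic in $x\notin x_Pq^\ZZ$, and
\begin{equation}\label{Mprop}
U^{-1}M^P_xU=M^P_{qx},\qquad M_x^P=\frac{-i\langle\,\cdot\,,f_P\rangle_\mu f_P}{1-x/x_P}+O(1)\quad(x\to x_P).
\end{equation}

\begin{lemma}\label{lax}
Let $P$ be a real point of $\mu\in\cM$, let $x\ne0$ be real with $x\notin x_Pq^\ZZ$, and put $M=M_x^P$. For $f,g\in\cH$,
\begin{align}
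(Q_1+xQ_2)(Mf,g)+(Q_1+xQ_2)(f,Mg)&=0,\label{skew}\\
\langle Mf,g\rangle_\mu+\langle f,Mg\rangle_\mu&=-[f\bar g,|f_P|^2]_\mu.\label{transport}
\end{align}
If $P\ne P_\infty$, put $s_j=\langle f_P,z^j\rangle_\mu$ and $R_j=1/(1+x_Pq^j)$. Then
\begin{equation}\label{deriv}
[z^{-k},|f_P|^2]_\mu=-i\sum_{j\in\ZZ}(R_{j+k}-R_j)\,s_{j+k}\bar s_j.
\end{equation}
\end{lemma}

\begin{proof}
A simple nonzero eigenvalue persists under weak perturbation of $\mu$, and its eigenfunction converges locally uniformly in $q_2<|z|<1/q_1$. All the terms are then continuous. So we may assume that $P\ne P_\infty$, that $\mu$ has a trigonometric polynomial density $\eta$, and that $f,g$ are Laurent polynomials. The eigenvalue equation now shows that the coefficients of $f_P$ decay faster than any exponential. Every function below is therefore holomorphic on $\CC^*$. A bar denotes the holomorphic continuation of the complex conjugate on $\TT$.

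Let $D_1f(z)=f(z/q_1)$ and $D_2f(z)=f(q_2z)$. These operators are multiplicative, they are symmetric in $L^2(d\theta)$, and they represent $Q_1$ and $Q_2$. Also $\overline{D_if}=D_i^{-1}\bar f$. The eigenvalue equation is
\[
\eta f_P=u_1+u_2,\qquad u_1=\lambda_PD_1f_P,\quad u_2=\lambda_Px_PD_2f_P,
\]
and we have
\begin{equation}\label{Du}
D_1\bar u_1=\lambda_P\bar f_P,\qquad D_2\bar u_2=\lambda_Px_P\bar f_P.
\end{equation}
Put $h=\eta|f_P|^2$, $A=\sum d_n\hat h(n)z^n$ and $S=(D_1-yD_2)^{-1}$. Then \eqref{M} says
\[
Mf=-i\bigl[f_P\,D_1S(\eta\bar f_Pf)-Af\bigr].
\]
The operator $D_1S$ is symmetric, and $K*h=-i(A-\bar A)$. Together with \eqref{smoothbr}, these two facts give \eqref{transport}.

Next put $J_i=f_P\bar u_i$. Then $J_1+J_2=h$, and \eqref{Du} gives $D_iJ_i=\bar J_i$. Since $h$ is real,
\[
h=D_1J_1+D_2J_2,\qquad\text{that is,}\qquad(D_1-D_2)J_2=(D_1-1)h.
\]
Hence $J_2=A+c$ with $c$ constant. The constant is real, because $D_2J_2=\bar J_2$. Using $\eta\bar f_P=\bar u_1+\bar u_2$, $D_1S-1=yD_2S$ and \eqref{Du}, we find
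\[
\begin{aligned}
i(M+ic)f&=f_P\,S\bigl[D_1(\bar u_1f)+yD_2(\bar u_2f)\bigr]\\
&=\lambda_Pf_P\,S\bigl[\bar f_P\,(D_1+xD_2)f\bigr].
\end{aligned}
\]
The last expression is symmetric with respect to $Q_1+xQ_2$. This proves \eqref{skew}.

Finally,
\[
\eta\,K*h=-i\eta(J_2-\bar J_2)=-i(u_1\bar u_2-u_2\bar u_1).
\]
The coefficients of $u_1$ and $u_2$ are $R_js_j$ and $(1-R_j)s_j$. Taking the $k$th Fourier coefficient gives \eqref{deriv}.
\end{proof}

\subsection{The propagator}

Let $\mu_t$ be a continuous curve in $\cM$, defined on an interval containing $0$. Let $P_1,\dots,P_l$ be real points of $\mu_t$ which vary continuously with $t$ and have fixed $x_i=x_{P_i}$. Suppose that, for real constants $c_i$,
\begin{equation}\label{genflow}
\frac d{dt}\int\varphi\,d\mu_t=\sum_ic_i\,[\varphi,|f_{P_i}|^2]_{\mu_t}.
\end{equation}
Equation \eqref{eq} is the case of the single point $P_\infty$ with $c=H$. Define $W_x(t)$ by
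\[
\dot W_x=\Bigl(\sum c_iM^{P_i}_x\Bigr)W_x,\qquad W_x(0)=1.
\]
It is invertible and holomorphic on $\Omega=\CC^*\setminus\bigcup x_iq^\ZZ$, and $W_{qx}=U^{-1}W_xU$.

\begin{proposition}\label{prop}
\textup{(i)} For real $x\in\Omega$, the operator $W_x(t)$ preserves $Q_1+xQ_2$, and $\langle W_xf,W_xg\rangle_{\mu_t}=\langle f,g\rangle_{\mu_0}$.

\textup{(ii)} $B_x(\mu_t)W_x=W_xB_x(\mu_0)$. The spectrum of $B_x$ is conserved for every $x$.

\textup{(iii)} Let $x_*$ be one of the $x_i$. For $x_i=x_*$, let $\Pi_i(x)$ be the Riesz projection of $B_x(\mu_0)$ which continues that of $P_i$ to $x$ near $x_*$. Then
\[
W_x(t)=\widetilde W_x(t)\exp\Bigl(-\frac{it}{1-x/x_*}\sum_{x_i=x_*}c_i\Pi_i(x)\Bigr),
\]
where $\widetilde W_x(t)$ is holomorphic and invertible near $x_*$.
\end{proposition}

\begin{proof}
Part (i) follows by differentiating and using \eqref{skew} and \eqref{transport}. By \eqref{Bprop} it implies the identity in (ii) for real $x$, and hence for all $x$ by analytic continuation. The determinant $\det(1-uB_x)$ is analytic in $x$, so it is conserved also at the points $x_iq^\ZZ$.

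For (iii), let $\Pi_i(x,t)$ be the corresponding projection for $\mu_t$. By (ii) it is defined on a neighbourhood of $x_*$ independent of $t$, and $\Pi_i(x,t)W_x=W_x\Pi_i(x)$. Thus $\widetilde W_x$, defined by the displayed formula, solves a linear differential equation with coefficient
\[
\sum_ic_iM_x^{P_i}+\frac{i}{1-x/x_*}\sum_{x_i=x_*}c_i\Pi_i(x,t).
\]
By \eqref{Mprop}, this coefficient is holomorphic at $x_*$.
\end{proof}

For $\mu\in\cM_N$, let $\cI(\mu)$ be the set of measures in $\cM_N$ for which the matrix $B_x$ on $L^2$ has the same characteristic polynomial as for $\mu$, for all $x$. This set is compact. Indeed the trace fixes the mass, and a weak limit has the same $N$ nonzero eigenvalues at $x=1$, so it has $N$ atoms. Each $G_P$ is smooth near $\cI(\mu)$. By Propositions \ref{bracket} and \ref{prop}(ii), these Hamiltonians Poisson commute and their flows preserve $\cI(\mu)$. Their flows on $\cI(\mu)$ are therefore complete and commute. This includes the flow of $H$.

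\section{Solving the initial value problem}\label{ivp}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Uniqueness.} Let $\mu_t$ and $\mu'_t$ be solutions with the same initial value, and let $W_x$ and $W'_x$ be their propagators. Fix $t$ and put $V_x=W_x'W_x^{-1}$.

The exponential factor in Proposition \ref{prop}(iii) depends only on $\mu_0$, so $V_x$ is holomorphic at $x=-1$. Since $V_{qx}=U^{-1}V_xU$, it is holomorphic on all of $\CC^*$. Its Laurent coefficients satisfy $q^kV^{(k)}=U^{-1}V^{(k)}U$. By \eqref{Unorm},
\[
\|V^{(k)}\|\le q^{|k|-1/2}\|V^{(k)}\|,
\]
so $V^{(k)}=0$ for $k\ne0$. Thus $V$ is independent of $x$ and commutes with $U$. It is therefore multiplication by the function $e=V1\in\cH$.

The operator $V$ preserves $Q_1+xQ_2$ for all $x>0$, hence it preserves both $Q_1$ and $Q_2$. So $|e|=1$ almost everywhere on $\partial\An$, and $|e|\le1$ in $\An$. The same argument applies to $V^{-1}$ and $1/e$. Hence $e$ is a constant of modulus one. Proposition \ref{prop}(i) now gives
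\[
\langle f,g\rangle_{\mu_t'}=\langle Vf,Vg\rangle_{\mu'_t}=\langle f,g\rangle_{\mu_t},
\]
that is, $\mu_t'=\mu_t$.

\emph{Existence and continuity.} Suppose that $\mu_0^j\to\mu_0$ and that each $\mu_0^j$ has a global solution. The masses are conserved and bounded. Hence, for each $k$, the functions $t\mapsto\hat\mu^j_t(k)$ have a common Lipschitz constant. Every subsequence has a further subsequence which converges locally uniformly in $t$. The limit is a solution, because $[\varphi,1]_\mu$ is continuous in $\mu$. By uniqueness the whole sequence converges. Taking for $\mu_0^j$ measures with finitely many atoms proves existence. The same argument with arbitrary $\mu_0^j$ proves continuity.
\end{proof}

\section{The spectral curve of $N$ particles}\label{curve}

In this section $\mu\in\cM_N$, and $B_x$ is the $N\times N$ matrix on $L^2(\mu)$. Take the reduced curve $\det(\lambda-B_x)=0$ modulo $(x,\lambda)\sim(qx,\lambda/q_1)$. Let $\Gamma$ be its normalisation, completed over $x=-1$. It is a compact Riemann surface covering $E=\CC^*/q^\ZZ$.

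We use Rellich's theorem \cite[II.6]{Kato}: a holomorphic matrix family which is Hermitian on the real axis has holomorphic eigenvalues and eigenprojections near that axis. At $x=-1$ we apply it to $(1+x)B_x$. It shows that $\Gamma$ is unramified over real $x$, and that $\lambda$ is real there. It also shows that $\lambda$ has exactly one pole, the simple pole $P_\infty$.

Write $\log x=\xi+is$, and let $\Sigma$ be the part of $\Gamma$ where $0\le s\le\pi$. Its boundary circles over $x>0$ will be called \emph{ovals}. Define $\beta\in(0,1)$ by $q^\beta=q_1$. The function
\[
w=\log\lambda+\beta\log x
\]
is then unchanged by the identification. For $0<s<\pi$, every $a_n(x)$ has argument in $(-s,0)$. Hence $\lambda\ne0$ there, and $-s\le\arg\lambda\le0$. So $w$ is single-valued and holomorphic on the part $s<\pi$ of $\Sigma$, with
\begin{equation}\label{imw}
|\im w|\le\pi,\qquad\im w=0\ \text{ on the ovals}.
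\end{equation}

\begin{proposition}\label{planar}
The eigenvalues of $B_x$ are generically distinct. The surface $\Sigma$ is connected and has genus zero. Its boundary consists of ovals $o_1,\dots,o_r$ and one circle $o_0$ over $x<0$. The plane curve $\det(\lambda-B_x)=0$ is nonsingular over $\im x>0$.
\end{proposition}

\begin{proof}
On a component of $\Gamma$ which does not contain $P_\infty$, the function $\re w$ is subharmonic, hence constant. Then $w$ is locally constant. Continuing from $s=0$ to $s=\pi$ gives $\arg\lambda=-\beta\pi$, which contradicts the reality of $\lambda$. So $\Gamma$ is connected. The eigenvalue with a pole has multiplicity one, so $\Gamma\to E$ has degree $N$. Since $\Gamma$ is the double of $\Sigma$, the surface $\Sigma$ is connected.

Let $r'$ be the number of boundary circles over $x<0$. Let $n_+$ and $n_-$ count the meetings of pairs of analytic eigenvalue branches over $x>0$ and $x<0$, in one period. Compare the analytic branches with the eigenvalues ordered by size. The monodromy around the circle $x>0$ is a product of at most $n_+$ transpositions. Around $x<0$ it is a product of at most $n_-$ transpositions and one $N$-cycle, which arises as one eigenvalue passes through $\infty$. Hence
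\[
r\ge N-n_+,\qquad r'\le1+n_-.
\]

The discriminant of $B_x$ is multiplied by a constant under $x\mapsto qx$, so it has as many zeros as poles on $E$. The eigenvalue at $P_\infty$ contributes a pole of order $2(N-1)$. Each real meeting contributes a zero of order at least two. The nonreal zeros come in conjugate pairs. The number $Z$ of zeros with $0<s<\pi$ thus satisfies
\[
Z\le N-1-n_+-n_-\le r-r'.
\]
Now $Z=b+2\delta$, where $b$ is the total ramification of $\Sigma$ and $\delta$ is the sum of the $\delta$-invariants of the singular points over $0<s<\pi$. If $g$ is the genus of $\Sigma$, the Riemann--Hurwitz formula gives $2-2g-r-r'=-b$. Therefore
\[
2g+2\delta=2-r-r'+Z\le2-2r'.
\]
Since $r'\ge1$, this forces $g=\delta=0$ and $r'=1$.
\end{proof}

\section{Computation of the motion on the invariant tori}\label{tori}

\subsection{The periods}

Keep $\mu\in\cM_N$. Its real points lie on $\partial\Sigma$, and they make up all but finitely many of the points there. Let $h_n$ be the harmonic function on $\Sigma$ which equals $1$ on $o_n$ and $0$ on the other boundary circles. For a real point $P$ define $\varpi(P)\in\RR^r$ by
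\[
\varpi_n(P)=\pi\,\partial_sh_n(P),\qquad n=1,\dots,r,
\]
the derivative being taken in the local coordinate $\xi+is$.

We have $\sum_{n\ge1}h_n=1-s/\pi$, and each $\partial_sh_n$ is nonpositive on $o_0$. Hence
\begin{equation}\label{freq}
\sum_n|\varpi_n(P_\infty)|=1.
\end{equation}
The vectors $\varpi(P)$ span $\RR^r$. Otherwise some nontrivial combination of $h_1,\dots,h_r$ would have zero normal derivative on all of $\partial\Sigma$. It would then be constant, and so zero, since it vanishes on $o_0$.

The next lemma is a form of the linearisation of \cite{KZ}. Its formulation through characters of a planar domain is borrowed from the theory of reflectionless operators; see \cite{SY}.

\begin{lemma}\label{period}
If $\sum c_i\varpi(P_i)\in2\pi\ZZ^r$, then the time-one flow of $\sum c_iG_{P_i}$ fixes every point of $\cI(\mu)$.
\end{lemma}

\begin{proof}
For a real point $P$, let $u_P$ be the harmonic function on $\Sigma\setminus\{P\}$ which vanishes on the boundary and has the same singularity at $P$ as $\im(1-x/x_P)^{-1}$. It is $\pi$ times the Poisson kernel of $P$ with respect to $d\xi$, taken with sign $+$ on the ovals and $-$ on $o_0$. Let $\Psi_P$ be a multivalued holomorphic function with $\im\Psi_P=u_P$. By Green's formula, its period around $o_n$ is $\varpi_n(P)$. The ovals generate the homology of $\Sigma$. So
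\[
\Theta=\exp\Bigl(i\sum c_i\Psi_{P_i}\Bigr)
\]
is single-valued on $\Sigma\setminus\{P_i\}$. It has no zeros, it has modulus one on the boundary, and it extends across the boundary by reflection.

Take $\mu_0\in\cI(\mu)$, and let $\mu_1$ be its image under the flow. Let $\Theta(B_x)$ be the operator on $L^2(\mu_0)$ which acts on each eigenvector of $B_x$ by the value of $\Theta$ at the corresponding point of $\Sigma$. It is holomorphic and invertible for $x\in\Omega$ with $\im x\ge0$. On the real axis this follows from Rellich's theorem, which also shows that the operator is unitary there. Above the axis the plane curve is nonsingular. So $\Theta$ is locally the restriction of a holomorphic function of $(x,\lambda)$, and the holomorphic functional calculus applies.

By Proposition \ref{prop}(i) and analytic continuation, $W_x(1)$ maps the functions vanishing on the support of $\mu_0$ onto those vanishing on the support of $\mu_1$. It therefore induces an invertible map $L^2(\mu_0)\to L^2(\mu_1)$, which is unitary for real $x$. Put
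\[
V_x=W_x(1)\,\Theta(B_x):L^2(\mu_0)\to L^2(\mu_1).
\]
The essential singularities of the two factors cancel, by Proposition \ref{prop}(iii) and the choice of $\Psi_P$. Thus $V_x^{\pm1}$ is holomorphic for $\im x\ge0$, $x\ne0$. It is unitary for real $x$, and $V_{qx}=U^{-1}V_xU$.

On these $L^2$ spaces $U$ is unitary. The norms $\|V_x^{\pm1}\|$ are therefore subharmonic functions on the annulus $\{0\le s\le\pi\}\subset E$, equal to one on its boundary. Hence $V_x$ is unitary for all $x$. Being holomorphic, it is constant.

So a unitary map $V$ intertwines $U$ and $B_x$ for the two measures. Taking residues at $x=-1$ shows that $V1$ is a multiple of $1$, and the multiple has modulus one because the masses agree. The two measures therefore have the same moments.
\end{proof}

The flows commute, so there is a well-defined map $F:(\RR/2\pi\ZZ)^r\to\cI(\mu)$ which sends $\sum c_i\varpi(P_i)$ to the image of $\mu$ under the time-one flow of $\sum c_iG_{P_i}$. Choosing $r$ points whose vectors $\varpi(P)$ form a basis shows that $F$ is smooth. The solution of \eqref{eq} with initial value $\mu$ is
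\begin{equation}\label{linear}
\mu_t=F\bigl(tH\varpi(P_\infty)\bigr).
\end{equation}

\subsection{An estimate independent of $N$}

Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $B_1$. They label the points of $\Gamma$ over $x=1$. Number the ovals in the order in which they first occur in this list. Then $o_n$ contains a point over $x=1$ with $\lambda\le\lambda_n$.

\begin{proposition}\label{key}
If $H=1$, then $\bigl|\partial_{\vartheta_n}\widehat{F(\vartheta)}(k)\bigr|\le C_k\tau^{n/16}$ for all $\vartheta$ and $n$.
\end{proposition}

\begin{proof}
Fix $\vartheta$. Let $\chi_n$ be the real or the imaginary part of the derivative in question, and put $\chi=\sum\chi_nh_n$. This harmonic function equals $\chi_n$ on $o_n$ and $0$ on $o_0$. At a real point, $\pi\partial_s\chi(P)=\sum\chi_n\varpi_n(P)$. By the definition of $F$, this is the real or imaginary part of $[z^{-k},|f_P|^2]$, evaluated at the measure $F(\vartheta)$.

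\emph{The normal derivative.} Let $P$ be a real point on an oval, so that $q<x_P\le1$. In \eqref{deriv} we have $|R_{j+k}-R_j|\le C_kq^{|j|}$. Since $\sum_ja_j(x_P)|s_j|^2=\lambda_P$, we also have
\[
|s_j|^2\le\lambda_P/a_j(x_P)\le2\lambda_P\min(q_1,q_2)^{-|j|}.
\]
As $q/\min(q_1,q_2)=\tau<1$, the sum \eqref{deriv} is at most $C_k\lambda_P$ in absolute value. Write $w=w_1+iw_2$. The number $\lambda_P$ is comparable with $e^{w_1}$, and it is at most $\operatorname{tr}B_{x_P}\le C$. Therefore, for a suitable $C_k$,
\begin{equation}\label{neumann}
|\partial_s\chi|<C_ke^{w_1/8}\quad\text{on all the ovals.}
\end{equation}

\emph{The barrier.} On $\Sigma\setminus o_0$ put
\[
\Phi=e^{w_1/8}L,\qquad L=25-w_2^2-s^2-s.
\]
By \eqref{imw}, $1\le L\le25$. In a local conformal coordinate $w_1,w_2,s$ are harmonic, and $\nabla w_1$ and $\nabla w_2$ are orthogonal and of equal length. Hence
\[
\begin{aligned}
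e^{-w_1/8}\Delta\Phi&=\Bigl(\frac L{64}-2\Bigr)|\nabla w_1|^2-2|\nabla s|^2-\frac{2s+1}4\,\nabla w_1\cdot\nabla s\\
&\le-|\nabla w_1|^2-2|\nabla s|^2+2|\nabla w_1||\nabla s|\le0.
\end{aligned}
\]
On an oval $w_2=s=0$, so $\partial_sw_1=-\partial_\xi w_2=0$. Thus $\partial_s\Phi=-e^{w_1/8}$ there.

The functions $\pm\chi-C_k\Phi$ are subharmonic, and their upper limits at $o_0$ are nonpositive. By \eqref{neumann} they increase strictly in the inward direction at every point of every oval. They therefore have no maximum on an oval, and the maximum principle gives $|\chi|\le C_k\Phi$.

\emph{Conclusion.} Evaluating at the chosen point of $o_n$ over $x=1$ gives $|\chi_n|\le25C_k\lambda_n^{1/8}$. In \eqref{B}, the $j$th term at $x=1$ has rank one and norm $a_j(1)\le\tau^{|j|}$ on $L^2(\mu)$. Removing the at most $n-1$ terms with $|j|\le(n-2)/2$ shows that $\lambda_n\le C\tau^{n/2}$.
\end{proof}

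\subsection{Infinitely many particles}

\begin{proof}[Proof of Theorem \ref{T2}]
If $\mu_t$ is a solution, so is $c\mu_{ct}$ for $c>0$. We may therefore assume that $H=1$. Choose probability measures $\mu^N\in\cM_N$ which converge to $\mu_0$. Regard the corresponding maps $F^N$ as maps on $(\RR/2\pi\ZZ)^{\mathbb N}$, independent of the coordinates after the $r$th. Extend the frequency vectors $\omega^N=\varpi(P_\infty)$ by zeros.

By Proposition \ref{key}, all the $F^N$ satisfy \eqref{lip} with the same constants. They are thus equicontinuous maps from a compact space to the compact space of probability measures. Along a subsequence, $F^N\to F$ uniformly and, by \eqref{freq}, $\omega^N\to\omega$ in each coordinate. The limit satisfies \eqref{lip} and $\sum|\omega_n|\le1$. By \eqref{linear} and Theorem \ref{T1},
\[
\mu_t=\lim F^N(t\omega^N)=F(t\omega).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{rec}]
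Choose $n_0\le C_k|\log\varepsilon|$ so that the terms with $n>n_0$ in \eqref{lip} contribute at most $\varepsilon H/2$, for all modes $|l|\le k$. For any positive integer $m$, Dirichlet's approximation theorem gives $1\le j\le m^{n_0}$ with $\operatorname{dist}(jt_0\omega_n,0)\le2\pi/m$ for all $n\le n_0$. A suitable $m\le C_k/\varepsilon$ makes the remaining terms contribute at most $\varepsilon H/2$.
\end{proof}

\section{Invariant classes of densities}

Theorems \ref{T3} and \ref{T4} are proved by finite-dimensional approximation, following the scheme used for Gibbs measures in \cite{Bou}. Uniqueness among all measures is what identifies the limit.

\subsection{The truncated equation}

Put $\kappa_n^M=(1-n/M)\kappa_n$ for $1\le n<M$, and $K_M=\sum2\kappa^M_n\sin n\theta$. On real trigonometric polynomials $Y=\sum_{|n|<M}b_nz^n$ consider
\begin{equation}\label{gal}
\dot Y=K_M*e^Y.
\end{equation}
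In coordinates, $\dot b_0=0$ and $\dot b_n=-i\kappa_n^M\,\partial H/\partial\bar b_n$ for $1\le n<M$, where $H=\int e^Yd\theta/2\pi$. This Hamiltonian system preserves $H$ and Lebesgue measure in $b_1,\dots,b_{M-1}$. It also preserves
\[
\cE_M(Y)=\sum_{1\le n<M}n|b_n|^2/\kappa_n^M,
\]
whose time derivative is $\int Y'e^Yd\theta/2\pi=0$. Its flow is therefore global. The measures $\nu^M_t=e^{Y_t}d\theta/2\pi$ satisfy \eqref{eq} with $K_M$ in place of $K$.

\begin{lemma}\label{limit}
A sequence of curves $\nu^M_t$ with bounded masses is equicontinuous in $t$. If it converges locally uniformly, as $M\to\infty$, to a curve $\mu_t$ in $\cM$ which has no atoms for almost every $t$, then $\mu_t$ is a solution.
\end{lemma}

\begin{proof}
The numbers $\kappa_n-1$ decay exponentially, and
\[
\sum_{1\le n<M}2\Bigl(1-\frac nM\Bigr)\sin n\theta=\cot\frac\theta2-\frac{\sin M\theta}{2M\sin^2(\theta/2)}.
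\]
Hence the kernels $K_M(\theta-\theta')(\varphi(\theta)-\varphi(\theta'))$ are uniformly bounded, which gives equicontinuity. They converge to the kernel of \eqref{eq} uniformly on compact sets away from the diagonal. For almost every $t$ the diagonal is null for $\mu_t\otimes\mu_t$. We can therefore pass to the limit in the time-integrated equation.
\end{proof}

\subsection{The energy space}

We use the Lebedev--Milin inequality \cite{OPS}: for real $X\in H^{1/2}$,
\[
\log\int e^X\frac{d\theta}{2\pi}\le\hat X(0)+\sum_{n\ge1}n|\hat X(n)|^2.
\]
Applied to $4X$, it bounds $e^X$ in $L^4$ on bounded subsets of $H^{1/2}$. Combined with the compact embedding $H^{1/2}\subset L^2$, it has the following consequence.

\smallskip
$(*)$ If $X^j$ is bounded in $H^{1/2}$ and $e^{X^j}d\theta/2\pi\to\mu$, then $X^j$ converges weakly to some $X$, $e^{X^j}\to e^X$ in $L^2$, and $d\mu=e^Xd\theta/2\pi$. If also $\cE(X^j)\to\cE(X)$, then $X^j\to X$ in norm.

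\begin{proof}[Proof of Theorem \ref{T3}]
Solve \eqref{gal} with initial coefficients $b_n=(1-|n|/M)^{1/2}\hat X_0(n)$. Then
\[
\cE(Y_t)\le\cE_M(Y_t)=\cE_M(Y_0)\le\cE(X_0).
\]
By $(*)$, Lemma \ref{limit} and uniqueness, $\nu_t^M\to\mu_t$ and $d\mu_t=e^{X_t}d\theta/2\pi$. Here $X_t$ has the same mean as $X_0$, and $\cE(X_t)\le\cE(X_0)$. The equation $\partial_tX=K*e^X$ is the limit of \eqref{gal}. Applying the inequality to the same solution, started at time $t$ and run backwards, shows that $\cE$ is conserved. Continuity in norm now follows from Theorem \ref{T1} and $(*)$.

Write $\mu_t=F(t\omega)$, and let $T$ be the closure of $\RR\omega$, a compact group. By continuity, the flow sends $F(\vartheta)$ to $F(\vartheta+t\omega)$ for $\vartheta\in T$. So every point of $F(T)$ lies in the orbit closure of every other. By $(*)$, each such point is $e^Xd\theta/2\pi$ with $X\in H^{1/2}$ of the same mean, and $\cE$ cannot increase on passing to an orbit closure. Hence $\cE$ is constant on $F(T)$. By $(*)$ again, $F$ defines a norm continuous map $T\to H^{1/2}$. This is almost periodicity in norm.
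\end{proof}

\subsection{Multiplicative chaos}

The covariance of the field $X$ in Theorem \ref{T4} is $-\gamma^2\log|e^{i\theta}-e^{i\theta'}|$ plus a smooth function. We use the following standard result \cite{Kah,Ber,RV}. Let $\gamma^2<2$, and let $X_\varepsilon$ be the convolutions of $X$ with a smooth compactly supported approximate identity. There is a random measure $\mu$, the chaos of $X$, such that
\[
\int\varphi\,e^{X_\varepsilon-\frac12\EE X_\varepsilon^2}\frac{d\theta}{2\pi}\longrightarrow\int\varphi\,d\mu
\]
in mean for every continuous $\varphi$. Almost surely $\mu$ is nonzero and has no atoms.

\begin{proof}[Proof of Theorem \ref{T4}]
Let $Z_n$, $n\ge1$, be independent complex Brownian motions with $\EE|Z_n(u)|^2=u$. Realise the field by $\hat X(n)=\gamma(\kappa_n/2n)^{1/2}Z_n(1)$. Define a real trigonometric polynomial $Y^M$ by
\[
b_n=\gamma(\kappa_n/2n)^{1/2}Z_n(1-n/M),\qquad1\le n<M,
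\]
and choose the constant $b_0$ so that $\EE e^{Y^M}=1$. Let $\mathcal F_M$ be generated by the paths $Z_n$, $n<M$, up to the times $1-n/M$. These $\sigma$-fields increase, and together they determine $X$.

Taking conditional expectations in the definition of the chaos gives
\[
\EE[\mu\,|\,\mathcal F_M]=e^{Y^M}d\theta/2\pi=:\nu_0^M.
\]
By martingale convergence, $\nu_0^M\to\mu$ almost surely.

The law of $(b_1,\dots,b_{M-1})$ has density proportional to $\exp(-2\cE_M/\gamma^2)$, so it is invariant under \eqref{gal}. Hence $\nu^M_t$ has the same law as $\nu_0^M$ for every $t$. The masses have mean one, so by Lemma \ref{limit} the random curves $\nu^M$ are tight. By Skorokhod's theorem we may suppose that a subsequence converges almost surely, locally uniformly in $t$, to a curve $\mu_t$.

For each $t$, the measure $\mu_t$ has the law of the chaos. By Fubini's theorem, almost surely it has no atoms for almost every $t$. Lemma \ref{limit} shows that $\mu_t$ is a solution. By Theorem \ref{T1} it is the image of $\mu_0$ under the flow. The flow therefore preserves the law of the chaos.
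\end{proof}

\begin{thebibliography}{99}

\bibitem{Ber} N. Berestycki, An elementary approach to Gaussian multiplicative chaos, \emph{Electron. Commun. Probab.} 22 (2017), no. 27.

\bibitem{Bou} J. Bourgain, Periodic nonlinear Schr\"odinger equation and invariant measures, \emph{Commun. Math. Phys.} 166 (1994), 1--26.

\bibitem{CN} R. Chhaibi and J. Najnudel, On the circle, Gaussian multiplicative chaos and beta ensembles match exactly, arXiv:1904.00578.

\bibitem{FK} L. Feh\'er and C. Klim\v c\'\i k, Poisson--Lie interpretation of trigonometric Ruijsenaars duality, \emph{Commun. Math. Phys.} 301 (2011), 55--104.

\bibitem{GL} L. Gassot and T. Laurens, Global well-posedness for the ILW equation in $H^s(\TT)$ for $s>-\frac12$, arXiv:2506.05149.

\bibitem{GK} P. G\'erard and T. Kappeler, On the integrability of the Benjamin--Ono equation on the torus, \emph{Comm. Pure Appl. Math.} 74 (2021), 1685--1747.

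\bibitem{Kah} J.-P. Kahane, Sur le chaos multiplicatif, \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985), 105--150.

\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{KKS} D. Kazhdan, B. Kostant and S. Sternberg, Hamiltonian group actions and dynamical systems of Calogero type, \emph{Comm. Pure Appl. Math.} 31 (1978), 481--507.

\bibitem{KS} P. Koroteev and A. Sciarappa, Quantum hydrodynamics from large-$n$ supersymmetric gauge theories, arXiv:1510.00972.

\bibitem{KZ} I. Krichever and A. Zabrodin, Spin generalization of the Ruijsenaars--Schneider model, the non-abelian two-dimensionalized Toda lattice, and representations of the Sklyanin algebra, \emph{Russian Math. Surveys} 50 (1995), 1101--1150.

\bibitem{Mar} I. Marshall, A new model in the Calogero--Ruijsenaars family, \emph{Commun. Math. Phys.} 338 (2015), 563--587.

\bibitem{MT} H. P. McKean and E. Trubowitz, Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points, \emph{Comm. Pure Appl. Math.} 29 (1976), 143--226.

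\bibitem{OPS} B. Osgood, R. Phillips and P. Sarnak, Extremals of determinants of Laplacians, \emph{J. Funct. Anal.} 80 (1988), 148--211.

\bibitem{RV} R. Rhodes and V. Vargas, Gaussian multiplicative chaos and applications: a review, \emph{Probab. Surv.} 11 (2014), 315--392.

\bibitem{RS} S. N. M. Ruijsenaars and H. Schneider, A new class of integrable systems and its relation to solitons, \emph{Ann. Phys.} 170 (1986), 370--405.

\bibitem{ST} J. Shiraishi and Y. Tutiya, Periodic ILW equation with discrete Laplacian, \emph{J. Phys. A} 42 (2009), 404018; arXiv:0904.2644.

\bibitem{SY} M. Sodin and P. Yuditskii, Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions, \emph{J. Geom. Anal.} 7 (1997), 387--435.

\bibitem{ZZ} A. Zabrodin and A. Zotov, Self-dual form of Ruijsenaars--Schneider models and ILW equation with discrete Laplacian, arXiv:1711.01036.

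\end{thebibliography}

\end{document}
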